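\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\euc}{g_{\rm euc}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
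\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Follow-up question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Holes in the singular set]{On holes in the singular set of minimal hypersurfaces in analytic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study minimal hypersurfaces in Euclidean space, or in any real-analytic metric, near singularities modeled on $\bC\times\R^k$. Here $k\ge1$ is arbitrary and $\bC$ is a strictly stable, strictly minimizing, integrable cone. We prove that, outside a set of Hausdorff dimension at most $k-1$, these singularities form a real-analytic $k$-dimensional manifold. We do not assume that the singular set has no holes. In particular, near a point of an $m$-dimensional area-minimizing boundary with a tangent cone $C_{3,3}\times\R^{m-7}$, the singular set is either an analytic $(m-7)$-manifold or has dimension at most $m-8$. The bound is sharp, and it fails for smooth metrics. The proof rests on a convexity inequality for the scale at which the hypersurface stops being conical, obtained by solving the minimal surface equation along complex deformations of the spine.
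\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The singular set of an $m$-dimensional area-minimizing hypersurface has dimension at most $m-7$ \cite{Fed}, and it is $(m-7)$-rectifiable with locally finite measure \cite{Sim95,NV}. In a smooth ambient metric it can nevertheless be very irregular. Consider the quadratic cones
\[
 C_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:q|x'|^2=p|x''|^2\}.
\]
Simon \cite{Sim23} realized every closed subset of $\R^k$ as the singular set of a stable minimal hypersurface with tangent cones $C_{p,q}\times\R^k$, and Liu \cite{Liu} showed that such examples minimize area. Halavati--Spolaor \cite{HS1} made isolated conical singularities accumulate at a cylindrical one. These constructions all use non-analytic metrics. What happens in Euclidean space, or in an analytic metric, is posed as an open problem in \cite{Sim24,MP}. For $k=1$, conjectures excluding such behavior appear in \cite{Sz,HS1}.

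The difficulty is the possible presence of \emph{holes}: parts of the spine near which no point has the density of the cone. The regularity theory of Simon \cite{Sim93} shows that the singular set is a manifold if there are no holes at any scale. Topology does not prevent holes, because a minimizing cone can be smoothed on either side \cite{HaS}. Thus even a Cantor set of positive $k$-dimensional measure has not been excluded in Euclidean space. In this paper we exclude it, together with all fractal sets of dimension greater than $k-1$.

We call a nonflat minimal hypercone $\bC\subset\R^{n+1}$ with smooth link \emph{admissible} if it is strictly stable and strictly minimizing in the sense of \cite{HaS}, and \emph{integrable}. The last condition means that the nearby minimal cones form a manifold whose tangent space is the space of Jacobi fields of degree one. All minimizing quadratic cones are admissible \cite[Proposition~2.7]{SS}. This includes $C_{3,3}$ and $C_{2,4}$, the only known singular minimizing hypercones in $\R^8$. The cubic isoparametric cones in $\R^{14}$ and $\R^{26}$ are further examples \cite{Sol,TZ}.

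Throughout, $V$ is a stationary integral varifold of codimension one in a real-analytic Riemannian manifold, $\Theta$ denotes density, and $k\ge1$. Let $\cR_k$ be the set of singular points near which $\Sing V$ is a $k$-dimensional real-analytic submanifold on which $\Theta_V$ is constant.

\begin{theorem}[Dichotomy in codimension seven]\label{thm:dichotomy}
Suppose that one tangent cone of $V$ at $p$ is $C_{3,3}\times\R^k$ or $C_{2,4}\times\R^k$, with multiplicity one. Then either $p\in\cR_k$, or $p$ has a neighborhood $U$ with
\[
 \dim_{\cH}\bigl(\{\Theta_V\ge\Theta_V(p)\}\cap U\bigr)\le k-1.
\]
If $V$ is an area-minimizing boundary and the cone is $C_{3,3}\times\R^k$, then in the second case $U$ can be chosen so that $\dim_{\cH}(\Sing V\cap U)\le k-1$.
\end{theorem}

\begin{theorem}[Analyticity of the top stratum]\label{thm:structure}
Let $\mathcal S_k$ be the set of singular points of $V$ at which every tangent cone invariant under $k$ independent translations is a multiplicity-one cylinder $\bC\times\R^k$ with $\bC$ admissible. Then
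\[
 \dim_{\cH}(\mathcal S_k\setminus\cR_k)\le k-1.
\]
In particular, let $V$ be an area-minimizing boundary of dimension $m\ge8$ whose singular tangent cones of the form $\bC\times\R^{m-7}$ all have $\bC$ admissible. Then $\Sing V$ is the union of a real-analytic $(m-7)$-manifold and a closed set of dimension at most $m-8$.
\end{theorem}

Both results follow from the next theorem. It says that the no-holes condition holds automatically once the points of high density have positive Hausdorff content $\cH^d_\infty$ in some dimension $d>k-1$.

\begin{theorem}[Absence of holes]\label{thm:holes}
Let $\bC\subset\R^{n+1}$ be admissible. Let $g_i$ be metrics on balls exhausting $\R^{n+1+k}$, with holomorphic extensions converging to $\euc$ locally uniformly on $\CC^{n+1+k}$. Let $V_i$ be $g_i$-stationary integral varifolds converging to $\bC\times\R^k$ with multiplicity one, and put $\cZ_i=\{\Theta_{V_i}\ge\Theta(\bC)\}$. Suppose that
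\[
 \liminf_{i\to\infty}\cH^d_\infty(\cZ_i\cap B_1)>0\qquad\text{for some }d>k-1.
\]
Then, for large $i$, both $\Sing V_i$ and $\cZ_i$ coincide in $B_4$ with the graph of a real-analytic $1$-Lipschitz map $B_4^k\to\R^{n+1}$, along which the density is $\Theta(\bC)$.
\end{theorem}

For singular sets of the kind constructed by Simon this gives the following.

\begin{corollary}\label{cor:simon}
Let $V$ be stationary for an analytic metric on $\R^{n+1}\times\R^k$, with $\Sing V=\{0\}\times E$. Suppose that all singular tangent cones are multiplicity-one copies of $\bC\times\R^k$, for one admissible $\bC$. Then $E=\R^k$ or $\dim_{\cH}E\le k-1$.
\end{corollary}

\begin{remark*}
The bound $k-1$ is sharp. Sz\'ekelyhidi \cite{Sz} constructed Euclidean area-minimizing hypersurfaces with an isolated singularity and tangent cone $\bC\times\R$, and one can multiply them by $\R^{k-1}$. By \cite{Sim23}, all four statements fail for smooth metrics.
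\end{remark*}

\subsection{Relation to earlier regularity and rigidity results}
Under the no-holes hypothesis, Simon \cite{Sim93} proved that the singular set is $C^{1,\alpha}$, and Halavati--Spolaor \cite{HS2} upgraded this to analyticity. Mazzeo--Parker \cite{MP} proved analyticity of the singular curves that they construct in higher codimension. Without that hypothesis, Huang--Zhao \cite[Theorem~1.3]{HZ} treated Euclidean minimizers whose top-stratum cones are those of Theorem~\ref{thm:dichotomy}. They showed that the singular set is \emph{contained in} countably many $C^{1,\beta}$ graphs, up to a set of dimension $k-1$. Such a containment allows arbitrary holes.

The closest result that uses the Euclidean metric against holes is the unique continuation theorem of Sz\'ekelyhidi \cite[Theorem~1.2]{Sz}: a hypersurface that approaches $\bC\times\R$ to infinite order equals it. He deduced that an $O(p+1)\times O(q+1)$-invariant hypersurface with tangent cone $C_{p,q}\times\R$, $p+q>6$, is the cylinder or has an isolated singularity. Without symmetry, a hypersurface with many singular points need not be close to any cylinder to high order. Our proof needs no such comparison surface.

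Theorems~\ref{thm:structure} and~\ref{thm:holes} use only classical results. Theorem~\ref{thm:dichotomy} also uses a rigidity theorem from the preprint \cite{HZ}, and its last sentence uses the least-volume theorem of the preprint \cite{OAI}. Both are stated in Section~\ref{sec:singular}.

\subsection{The proof: main ingredients}
Consider the Simons cone. Near the spine, the slice of $V$ at $y\in\R^k$ differs from a nearby cone by a term $\lambda(y)r^{-2}$, and the holes are the regions where $\lambda\ne0$. If $\lambda$ were analytic we would be done. But the smoothed slices contribute terms such as $|\lambda|^{4/3}r^{-3}$, which are not analytic at the zeros of $\lambda$.

\smallskip\noindent\emph{Holomorphic approximation.}
Suppose $V$ is nearly conical down to distance $e^{-T}$ from the spine. We remove a thinner tube and solve the equation again with analytic data on its boundary. This changes $\lambda$ by much less than its largest possible size. The new solution extends holomorphically in $y$, and it has a finite-dimensional holomorphic \emph{defect} $q$, which replaces $\lambda$. Its size decides over which ball the construction can be repeated at a larger depth.

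\smallskip\noindent\emph{Steep contours.}
The ball may shrink only slightly from one depth to the next. We therefore need a complex domain that is nearly invariant under $z\mapsto e^{i\theta}z$. We reach almost the whole Lie ball, which is the domain to which harmonic functions extend \cite{Sic}. The Jacobi operator remains coercive along the steep contours needed to sweep it out.

\smallskip\noindent\emph{Convexity.}
Let $s(T)$ be the radius available at depth $T$. A three-lines argument shows that $-\log s(T)$ is almost convex. Either $s(T)$ stays bounded below, and there are no holes, or it drops quickly. In the second case the points of high density lie in a very thin sublevel set of $q$.

\smallskip
Several tools are adapted from earlier work. Proofs of analyticity by complex deformation of the domain, or by dependence on a parameter, are classical \cite{Mor,Ang}. Our parametrization is a simpler relative of the slice in \cite{HS2}. Lemma~\ref{lem:nonconc} is a variant of the nonconcentration estimates in \cite{Sim94,Sz,ES}, and Section~\ref{sec:density} uses monotonicity as in \cite{Sim93}.

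\subsection{Questions}
We say nothing about the exceptional set beyond its dimension. For $k=1$ we obtain dimension zero, which is weaker than the isolatedness conjectured in \cite{Sz,HS1}. For $k\ge2$ we leave the following questions open.

\begin{question}
Does the exceptional set in Theorem~\ref{thm:structure} have locally finite $\cH^{k-1}$ measure?
\end{question}
\begin{question}
Does Theorem~\ref{thm:structure} hold without integrability?
\end{question}

\subsection{Organization}
Section~\ref{sec:holes} deduces Theorem~\ref{thm:holes} from two propositions on the defect, which are proved in Sections~\ref{sec:defect} and~\ref{sec:bounds}. Section~\ref{sec:singular} proves the remaining results. Appendix~\ref{app:weighted} contains the weighted estimates, and Appendix~\ref{app:psh} an estimate for plurisubharmonic functions.

\section{Absence of holes}\label{sec:holes}
We first define what it means for $V$ to be conical down to a given depth over a complex ball. We then state the two propositions and use them to compare the radii available at three consecutive depths.

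\subsection{Notation and preliminary results}
Fix an admissible cone $\bC\subset\R^{n+1}$ with link $\Sigma$ and unit normal $\nu$. Ambient points are $X=(x,y)\in\R^{n+1}\times\R^k$. Points of $\bC\setminus\{0\}$ are denoted by $\xi$, and $r=|\xi|$. We write $B_s$ for real balls and $\BB_s$ for balls in $\CC^k$.

Put $\beta=(n-2)/2$. The homogeneous solutions of the Jacobi operator $L_\bC=\Delta+|A|^2$ are $r^{d_j}\phi_j$ and $r^{-2\beta-d_j}\phi_j$, where the $\phi_j$ form an orthonormal basis of $L^2(\Sigma)$. We have $d_1<0$, and strict stability gives $-\beta<d_1\le d_2\le\cdots$. Fix $\alpha\in(0,1/10)$ such that every $d_j\ne1$ satisfies $|d_j-1|\ge8\alpha$, and set
\begin{equation}\label{eq:constants}
 \kappa=\beta+d_1,\qquad \mu=\beta-\frac\kappa2,\qquad
 \eta=\frac{\alpha}{20(1+\beta)},\qquad c=\frac{\eta\kappa}{6(2+\beta)}.
\end{equation}
Thus $-d_1<\mu<\beta$ and $c<\eta/6$. Three more constants are chosen later, in this order: $\vartheta$ small, $\delta$ small, and $T_0$ large. We always assume $T\ge T_0$. Unless stated otherwise, $C$ denotes a constant depending only on $\bC,k,\vartheta$. We write
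\[
 a\lesssim b\qquad\text{if}\qquad a\le T^Cb.
\]

In Sections~\ref{sec:holes}--\ref{sec:bounds}, $V$ is stationary in $B_{100}$ for a metric $g$ that extends holomorphically to the complex ball of radius $200$, with $|g-\euc|\le\delta$ there. We take $V$ so close to $\bC\times\R^k$ that it is a small smooth graph over it in $B_{10}\cap\{|x|\ge1/2\}$. By monotonicity, we may also assume that its density ratios in balls contained in $B_{10}$ are at most $\frac32\Theta(\bC)$.

\smallskip\noindent\emph{Norms.}
A \emph{cell of size $\rho$} is a set $\{\rho\le r\le4\rho\}\times\{|z-z_0|<\rho\}$, intersected with the domain under consideration. Here $z$ is a real or complex spine variable. Let $|v|_{j,\rho}$ be the supremum over these cells of the $C^{j,1/2}$ norm of $v$, after the cell is dilated to unit size. We use the same notation for functions of $\xi$ alone, and put
\[
 \|v\|_{j,w}=\sup_\rho\rho^w|v|_{j,\rho}.
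\]

\smallskip\noindent\emph{Parametrization.}
For a function $u$ on an annulus of $\bC$, let $\Pi u(r)\in\CC^{n+1}$ be the vector such that $\Pi u(r)\cdot\nu$ is the $L^2(\Sigma)$-projection of $u(r\,\cdot)$ onto the translation fields $\gamma\cdot\nu$. If $u=u(\xi,z)$, put
\[
 W_u=\Pi u+(u-\Pi u\cdot\nu)\nu,\qquad F_u=(\xi+W_u,z),\qquad
 \langle u\rangle=\sup|W_u|+\|DW_u\|_{1,0},
\]
where $D=(\nabla_\xi,\partial_z)$. The map $u\mapsto W_u$ is linear, $W_u\cdot\nu=u$, and $W_{\gamma\cdot\nu}=\gamma$.

Thus, at each radius, a slice of $F_u$ is a normal graph over a translate of $\bC$, centered so that the graph function has no translation mode. The derivative of this mode with respect to the center is close to $-\mathrm{Id}$. The implicit function theorem therefore gives two facts. First, a smooth hypersurface has locally at most one such parametrization near a given one. Second, suppose that $F_{u_0}$ is a minimal cylinder close to $\bC\times\R^k$. A normal graph over it, of size $\eps\rho$ in scale-invariant $C^4$ near a cell of size $\rho$, is $F_u$ with $|u-u_0|_{2,\rho}\le C\eps\rho$, provided $\eps$ is small.

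We say that $V$ is \emph{graphical to depth $T$ over $B_s$} if there is a real function $u^V$ on $\{e^{-T}\le r\le4\}\times B_s$, with $\langle u^V\rangle\le2\delta$, such that $F_{u^V}$ parametrizes part of the multiplicity-one regular set of $V$, and every other point $(x,y)\in\spt V$ with $|x|<2$, $|y|<s$ satisfies
\begin{equation}\label{eq:core}
 |x-\Pi u^V(e^{-T},y)|<2e^{-T}.
\end{equation}
Continuing inward from $r=4$ shows that $u^V$ is unique. In particular it does not depend on $T$ or $s$.

\smallskip\noindent\emph{The equation.}
Let $\mathbf n$ be the covector that annihilates $DF_u$ and satisfies $\mathbf n(\nu)=1$. With $F=F_u$ and the Christoffel symbols $\Gamma$ of $g$, the minimal surface equation is
\[
 \cM(u):=\mathbf n\bigl((F^*g)^{ab}(\nabla_a\nabla_bF+\Gamma(\partial_aF,\partial_bF))\bigr)=0.
\]
At each point of $\Sigma$, $r\cM(u)$ is a holomorphic function of $DW_u$, $rD^2W_u$, $g(F)$ and $r\partial g(F)$. It is therefore defined for complex $u$ and $z$. If $\langle u\rangle\le2\delta$, its linearization has the form
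\begin{equation}\label{eq:linearized}
 \cL v=L_\bC v+\sum_i\partial_{z_i}^2v+\sum_{j=0}^2r^{j-2}a_j\cdot D^j(v,\Pi v),
 \qquad \|a_j\|_{0,0}+\sup r|Da_2|\le C\delta.
\end{equation}

\smallskip\noindent\emph{Conical functions.}
Let $\fB=C^{2,1/2}(\bC\cap\{1\le r\le4\})$, and put
\[
 u_t(\xi)=e^tu(e^{-t}\xi),\qquad
 \fA=\{\gamma\cdot\nu+r\psi:\gamma\in\CC^{n+1},\ \psi\in C^{2,1/2}(\Sigma)\}.
\]
The elements of $\fA$ parametrize cones with vertex $\gamma$. The formulas $\gamma=2\Pi u(1)-\Pi u(2)$ and $\psi=u|_\Sigma-\gamma\cdot\nu$ define a bounded linear projection $\fB\to\fA$. The quotient norm $\|u_t\|_{\fB/\fA}$ measures the distance from a cone at radius $e^{-t}$.

\smallskip\noindent\emph{Complex domains.}
Write $z=y+i\tau\be$ with $\tau\ge0$ and $|\be|=1$, and let $y^\perp$ be the part of $y$ orthogonal to $\be$. Put
\[
 N(z)=\sqrt{(y\cdot\be)^2+(|y^\perp|+\tau)^2}+\vartheta\tau,\qquad D_s=\{N<s\}.
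\]
The square root equals $\bigl(|z|^2+\sqrt{|z|^4-|z\cdot z|^2}\bigr)^{1/2}$. This is the Lie norm, which is a complex norm on $\CC^k$. Hence $D_s$ is convex, $D_s\cap\R^k=B_s$, $\BB_{s/2}\subset D_s\subset\BB_s$, and
\begin{equation}\label{eq:rotation}
 N(e^\zeta z)\le e^{\re\zeta+\vartheta|\im\zeta|}N(z)\qquad(\zeta\in\CC).
\end{equation}

\begin{definition}\label{def:attainable}
A pair $(T,s)$ with $0<s\le1$ is \emph{attainable} if $V$ is graphical to depth $T$ over $B_s$ and there is a solution of $\cM(u)=0$ on $\{e^{-T}\le r\le4\}\times D_s$, holomorphic in $z$ and real for real $z$, such that:
\begin{enumerate}
\item[(a)] $\langle u\rangle\le(1-1/T)\delta$;
\item[(b)] $\|u_t(\cdot,z)\|_{\fB/\fA}\le(1-1/T)e^{-\alpha t}$ for $0\le t\le T$ and $z\in D_s$;
\item[(c)] over $B_s$, we have $u=u^V$ on $\{r=4\}$ and $\|u-u^V\|_{2,\beta}\le e^{-(1+\alpha+\beta)T}$.
\end{enumerate}
\end{definition}

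Attainability is preserved when $s$ decreases.

\subsection{Proof of Theorem~\ref{thm:holes}}
The first proposition constructs the defect and shows that its smallness suffices to increase the depth.

\begin{proposition}[Existence of the defect]\label{prop:defect}
Let $(T,s)$ be attainable, with $s\ge2/T$. There is a holomorphic map $q:\CC\times D_{s-1/T}\to\CC^{m_0}$, with $m_0=m_0(\bC)$, that has the following properties.
\begin{enumerate}
\item For $t\in\CC$ and $\tau\ge0$,
\begin{equation}\label{eq:growth}
 \begin{gathered}
 e^{7\alpha\tau}|q(t,z)|\le|q(t+\tau,z)|\le e^{(1+\mu)\tau}|q(t,z)|,\\
 |q(t\pm i\tau,z)|\le e^{C\delta\tau}|q(t,z)|.
 \end{gathered}
\end{equation}
\item Let $T+1\le T'\le(1+c)T$ and $s'\le s-1/T$. If $e^{\alpha T'}|q(T',\cdot)|\le1/T$ on $D_{s'}$, then $(T',s')$ is attainable.
\end{enumerate}
\end{proposition}

The second gives a converse, and shows that the defect detects holes.

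\begin{proposition}[Upper bounds for the defect]\label{prop:bounds}
The map $q$ also has the following properties.
\begin{enumerate}
\item If $(T',s')$ is attainable, with $T\le T'\le(1+c)T$ and $s'\le s$, then $e^{\alpha T'}|q(T',\cdot)|\lesssim1$ on $D_{s'-1/T}$.
\item If $\Theta_V(x_0,y_0)\ge\Theta(\bC)$, with $|x_0|<2$ and $|y_0|<s-1/T$, then
\[
 e^{\alpha t}|q(t,y_0)|\le e^{-\alpha cT}\qquad\text{for }t=(1+c/2)T.
\]
\end{enumerate}
\end{proposition}

The iteration starts and ends with the next lemma, proved in Section~\ref{sec:ends}.

\begin{lemma}\label{lem:ends}
\textup{(1)} There is $s_0=s_0(\bC,k)>0$ with the following property. If $V_i,g_i$ converge as in Theorem~\ref{thm:holes} and $T_0$ is fixed, then $(T_0,s_0)$ is attainable for $V_i$ when $i$ is large.

\textup{(2)} If $(T_j,s)$ is attainable for a sequence $T_j\to\infty$, then $\Sing V\cap\{|x|<2,\ |y|<s\}$ is the graph of an analytic $1$-Lipschitz map on $B_s$, and the density along it is $\Theta(\bC)$. All other points of $\spt V$ in this region have density one.
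\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
We may assume $d\le k$. Put $T_j=(1+c/2)^{j/2}T_0$. The ratio $\lambda_0=(T_{j+1}-T_j)/(T_{j+2}-T_j)$ depends only on $c$ and is less than $1/2$. Fix $\lambda_0<\lambda_1<\lambda_2<1/2$, and define $c_1>0$ by $(1-\lambda_2)/\lambda_2=1+2c_1$. For a large constant $K$, chosen before $T_0$, put
\[
 s_*=s_0e^{-2-(1+1/c_1)K},\qquad s_{**}=e^{-K}s_*.
\]
Dilate all $V_i$ by the factor $s_{**}/4$. This preserves the convergence hypotheses. Fix a large $i$ and drop it from the notation. Then $(T_0,s_0)$ is attainable, and
\begin{equation}\label{eq:content}
 \cH^d_\infty(\cZ\cap B_{s_{**}/4})\ge a_0s_{**}^d,
\end{equation}
with $a_0>0$ independent of $K$. Define inductively
\[
 s_{j+1}=\sup\{s\le s_j:(T_{j+1},s)\text{ is attainable}\},\qquad \Delta_j=\log(s_j/s_{j+1}),
\]
with $\sup\emptyset=0$. If $s_j\ge s_*$ for all $j$, the theorem follows from Lemma~\ref{lem:ends}(2). We show that no other case occurs.

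\medskip\noindent\textbf{Step 1. The convexity inequality.}
We claim that
\begin{equation}\label{eq:convexity}
 \Delta_{j+1}\ge(1+2c_1)\Delta_j-C_K/T_j\qquad\text{whenever }s_{j+2}\ge s_{**}.
\end{equation}
Write $T=T_j$, and let $q$ be the defect of the pair $(T,s_j-1/T)$. Put $a=s_j-2/T$, and define $L\ge0$ by $ae^{-L}=s_{j+2}-2/T$. Proposition~\ref{prop:bounds}(1) gives
\[
 e^{\alpha T}|q(T,\cdot)|\lesssim1\ \text{ on }D_a,\qquad
 e^{\alpha T_{j+2}}|q(T_{j+2},\cdot)|\lesssim1\ \text{ on }D_{ae^{-L}}.
\]
Fix $z$ with $N(z)<ae^{-\lambda_2L}$. On the rectangle $0\le\re w\le1$, $|\im w|\le H$, consider
\[
 \Phi(w)=e^{\alpha t}q\bigl(t,e^{L(\lambda_1-w)}z\bigr),\qquad t=(1+cw/2)T.
\]
If $\vartheta\le(\lambda_2-\lambda_1)/H$, then \eqref{eq:rotation} gives $N(e^{L(\lambda_1-w)}z)<ae^{-L\re w}$. Thus $\Phi$ is defined and holomorphic.

By \eqref{eq:growth}, $\log|\Phi|\le C\delta HT+C\log T$ on the vertical sides. On the horizontal sides the same bound holds after adding $T/4$. Their harmonic measure $\omega(H)$ at $\lambda_1$ tends to zero as $H\to\infty$. Since $\log|\Phi|$ is subharmonic, the first inequality in \eqref{eq:growth} gives
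\[
 \begin{aligned}
 \log\bigl(e^{\alpha T_{j+1}}|q(T_{j+1},z)|\bigr)
 &\le-3\alpha c(\lambda_1-\lambda_0)T+\log|\Phi(\lambda_1)|\\
 &\le\bigl(-3\alpha c(\lambda_1-\lambda_0)+\omega(H)+C\delta H\bigr)T+C\log T.
 \end{aligned}
\]
Choose $H$ large, then $\vartheta$, then $\delta$, so that the last bracket is negative. These choices do not depend on $K$. For large $T_0$, Proposition~\ref{prop:defect}(2) yields $s_{j+1}\ge ae^{-\lambda_2L}$. Taking logarithms gives $\Delta_j\le\lambda_2(\Delta_j+\Delta_{j+1})+C/(s_{**}T)$, which proves \eqref{eq:convexity}.

\medskip\noindent\textbf{Step 2. A large drop of the radius.}
Suppose that $s_j\ge s_*>s_{j+1}$ for some $j$. We claim that $s_{j+2}<s_{**}$.

Otherwise \eqref{eq:convexity} holds at all indices $l\le j$. Call $l$ \emph{large} if $\Delta_l\ge C_K/(c_1T_l)$. If $l\le j$ is large, then $\Delta_{l+1}\ge(1+c_1)\Delta_l$, and $l+1$ is large. The remaining $\Delta_l$ have sum at most one when $T_0$ is large. Therefore
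\[
 2+(1+1/c_1)K<\sum_{l\le j}\Delta_l\le1+(1+1/c_1)\Delta_j.
\]
Hence $\Delta_j>K$, so $j$ is large and $\Delta_{j+1}>K$. This gives $s_{j+2}<e^{-K}s_*$, a contradiction.

\medskip\noindent\textbf{Step 3. The points of high density have small content.}
With this $j$, let $T$ and $q$ be as in Step~1, and put
\[
 f(z)=e^{\alpha T_{j+2}}q(T_{j+2},z),\qquad M(\rho)=\sup_{\BB_\rho}\log|f|.
\]
Proposition~\ref{prop:bounds}(1) with $T'=T$ and \eqref{eq:growth} give $M(s_*/4)\le T/2$. Also $M(2s_{**})\ge-\log T$. Otherwise \eqref{eq:growth} and Proposition~\ref{prop:defect}(2) would make $(T_{j+1},2s_{**})$ and $(T_{j+2},2s_{**})$ attainable, contrary to Step~2. Since $M$ is convex in $\log\rho$,
\begin{equation}\label{eq:doubling}
 M(4s_{**})-M(2s_{**})\le CT/K.
\end{equation}

By \eqref{eq:content} and Frostman's lemma, $\cZ\cap\overline{B_{s_{**}/4}}$ carries a measure of mass at least $a_0s_{**}^d/C$ that gives mass at most $\rho^d$ to balls of radius $\rho$. Project it to $\R^k$ and average over translations by vectors in $B_{e^{-T}}$. Call the result $\mathfrak m$. By \eqref{eq:core}, $\cZ$ lies within $2e^{-T}$ of a Lipschitz graph. Thus $\mathfrak m(B_\rho(y))\le C\rho^d$ for $\rho\ge e^{-T}$. The averaging extends this bound to all $\rho$, because $d\le k$.

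Proposition~\ref{prop:bounds}(2) and Cauchy's estimate give $|f|\le2e^{-\alpha cT}$ on $\spt\mathfrak m$. Apply Lemma~\ref{lem:psh} on $\BB_{4s_{**}}$, using \eqref{eq:doubling}. We obtain
\[
 \frac{\alpha cT}2\,\mathfrak m(\R^k)\le\int\bigl(M(4s_{**})-\log|f|\bigr)\,d\mathfrak m\le\frac{C_dT}K\,s_{**}^d.
\]
Thus $a_0\le C_d/K$, with $C_d$ independent of $K$. This is false for large $K$.
\end{proof}

\section{Proposition~\ref{prop:defect}: The holomorphic defect}\label{sec:defect}
We fit a family of exact complex cones to the given solution and use it to extend that solution toward the spine. We correct the extension to an exact solution along complex contours. The defect consists of the modes of the corrected solution that grow relative to the cone as $r$ decreases.

\subsection{Complex cones and their Jacobi fields}
Let $b=(J,G)$ consist of a linear map $J:\CC^k\to\CC^{n+1}$ and a constant complex metric $G$, with $b$ near $b_0=(0,\euc)$. For $u=u(\xi)$, let $\cM_b(u)$ be the operator $\cM$ for the metric $G$, applied to $u+(Jz)\cdot\nu$. Then $\cM_b(u+\gamma\cdot\nu)=\cM_b(u)$. Put $\mathcal E(\psi;b)=r\cM_b(r\psi)$, a function on $\Sigma$, and let $\mathcal J$ be the complex span of the $\phi_j$ with $d_j=1$.

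\begin{lemma}\label{lem:family}
There is a holomorphic family $\psi(a;b)\in C^{2,1/2}(\Sigma)$, for $(a,b)$ near $(0,b_0)$ with $a\in\mathcal J$, such that $\mathcal E(\psi(a;b);b)=0$. If $\psi$ is small and $a$ is its projection to $\mathcal J$, then
\[
 \|\psi-\psi(a;b)\|_{C^{2,1/2}}\le C\|\mathcal E(\psi;b)\|_{C^{1/2}}.
\]
For real $(a,b)$, the corresponding hypersurface is linearly isometric to $\bC'\times\R^k$, where $\bC'$ is a minimal cone near $\bC$ with $\Theta(\bC')=\Theta(\bC)$.
\end{lemma}

\begin{proof}
The derivative of $\mathcal E$ in $\psi$ at $(0,b_0)$ is the Jacobi operator of $\Sigma$, whose kernel is $\mathcal J$. The inverse function theorem gives $\psi(a;b)$, with projection $a$ and with $\mathcal E(\psi(a;b);b)\in\mathcal J$, and it gives the estimate.

For real $b$, a linear change of coordinates makes $G$ Euclidean and the graph of $J$ equal to $\{0\}\times\R^k$. It identifies the small real zeros of $\mathcal E(\cdot\,;b)$ with the minimal cones near $\bC$. By integrability and invariance of domain, the corresponding values of $a$ contain a real open set. The holomorphic map $\mathcal E(\psi(a;b);b)$ therefore vanishes for all $a$ and all real $b$, hence identically. Finally, area is constant along a connected manifold of minimal links.
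\end{proof}

Let $(a,b)$ be within $C\delta$ of $(0,b_0)$, and let $P$ be the linearization of $\cM_b$ at $r\psi(a;b)$. It is homogeneous of degree $-2$, and it is an $O(\delta)$ perturbation of $L_\bC$ in every weighted norm. Put $w_0=1+4\alpha/3$. Neither $-\beta$ nor $w_0$ is an indicial root. Thus $L_\bC$ is invertible on the weighted H\"older spaces on $\bC\setminus\{0\}$ with growth $r^{-\beta}$ and $r^{w_0}$; see \cite{Maz}. By a Neumann series, so is $P$. Denote its two inverses by $G_-$ and $G_+$.

Let $\cK$ be the space of solutions of $PQ=0$ with $|Q|_{2,\rho}=O(\rho^{-\beta}+\rho^{w_0})$. It contains the space $\cT\subset\fA$ spanned by the translation fields and the functions $r\partial_a\psi(a;b)$.

\begin{lemma}\label{lem:modes}
There are a linear map $\pi:\cK\to\CC^{m_0}$ with kernel $\cT$ and a matrix $S$, both holomorphic in $(a,b)$, with the following properties.
\begin{enumerate}
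\item $\pi(Q_t)=e^{tS}\pi(Q)$ and $|S-S_0|\le C\delta$, where $S_0$ is diagonal with entries in $[8\alpha,1-d_1]$.
\item $|\pi(Q)|$ is comparable to $\|Q\|_{\fB/\fA}$. It is also comparable to the distance in $L^2(\{1\le r\le4\})$ from $Q-r\partial_rQ$ to the translation fields.
\item $\|Y_\tau\|_\fB\le Ce^{(1+\mu)\tau}\|Y\|_\fB$ for $Y\in\cK+\fA$ and $\tau\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the space with growth $r^{-\beta}+r^{w_0}$, the operator $L_\bC$ is surjective, as one sees by splitting the source near $r=1$. Its kernel $\cK_0$ is spanned by the $r^{d_j}\phi_j$ with $d_j\le1$. Hence $\cK$ is a graph over $\cK_0$ of slope $O(\delta)$, holomorphic in $(a,b)$. It is invariant under $Q\mapsto Q_t$. For $0\le t\le1$ this group is $O(\delta)$-close to the group on $\cK_0$. Its generator is therefore $O(\delta)$-close to the diagonal matrix with entries $1-d_j$.

The invariant subspace $\cT$ is $O(\delta)$-close to $\cK_0\cap\fA$, which consists of the translations and all modes of degree one. The remaining modes give coordinates $\pi$ on $\cK/\cT$. This proves (1). The comparisons in (2) hold on the span of these modes, and so they persist for small $\delta$.

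For (3), use (2) to write $Y=Q+Y'$ with $Q\in\cK$, $Y'\in\fA$ and $\|Q\|_\fB+\|Y'\|_\fB\le C\|Y\|_\fB$. The two terms grow at most at the rates $1-d_1+C\delta$ and $1$, which are less than $1+\mu$.
\end{proof}

\subsection{Extension toward the spine}\label{sec:extension}
Let $u$ be as in Definition~\ref{def:attainable}. Put
\[
 \sigma=e^{-T},\qquad R=\sigma^{1-c},\qquad \sigma_1=\sigma^{1+\eta},\qquad \Lambda=R^{1+\alpha+\mu}.
\]
The choices \eqref{eq:constants} give
\begin{equation}\label{eq:exponents}
 \Lambda\sigma_1^{-1-\mu}\le\sigma^{9\alpha/10},\qquad
 \Lambda\sigma_1^{\beta-\mu}\le\sigma^{3c}\sigma^{(1+c)(1+\alpha+\beta)}.
\end{equation}
Each time we use Cauchy estimates, cut off in $y$, or mollify a contour, we decrease $s$ by $\ell=1/(100T)$ without changing notation. This happens fewer than $50$ times in this section, and fewer than $50$ times in the next. Each $z$-derivative of bounded order then costs only a power of $T$.

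\smallskip\noindent\emph{The approximating cones.}
By (b), on each annulus of size $\rho$ the function $u(\cdot,z)$ is within $C\rho^{1+\alpha}$ of an element of $\fA$. On overlapping annuli the vertices of these elements differ by $C\rho^{1+\alpha}$, and their angular parts by $C\rho^\alpha$. Let $\gamma(z)\cdot\nu+r\psi(z)$ be the one given by the projection onto $\fA$ at radius $\sigma$. It is holomorphic in $z$, and summation gives
\begin{equation}\label{eq:fit}
 |u(\cdot,z)-\gamma(z)\cdot\nu-r\psi(z)|_{2,\rho}\le C\rho^{1+\alpha}\qquad(\sigma\le\rho\le1).
\end{equation}
By (a) and Cauchy estimates, $\gamma$, $\partial_z\gamma$ and $\psi$ are $O(\delta)$. Put $b(z)=(\partial_z\gamma(z),g(\gamma(z),z))$.

Suppose that a function $u'$ with $\langle u'\rangle\le2\delta$ is such that $u'-\gamma\cdot\nu$ and its first two $z$-derivatives are $\lesssim\rho$ in $|\cdot|_{2,\rho}$. Then the arguments of $r\cM(u')$ and $r\cM_{b(z)}(u')$ differ by $\lesssim\rho$. Hence, for $\rho\le\sigma^{1/4}$ and fixed $z$,
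\begin{equation}\label{eq:freeze}
 |\cM(u')-\cM_{b(z)}(u')|_{0,\rho}\lesssim1.
\end{equation}
Taking $u'=u$ and $\rho=\sigma$ gives $\mathcal E(\psi(z);b(z))=O(\sigma^\alpha)$. By Lemma~\ref{lem:family}, we may replace $\psi(z)$ in \eqref{eq:fit} by an exact solution $\psi(a(z);b(z))$. Set
\[
 u_c=\gamma(z)\cdot\nu+r\psi(a(z);b(z)).
\]

Let $\bar u$ equal $u$ for $r\ge2R$ and $u_c$ for $r\le R$, with interpolation by a radial cutoff. Then \eqref{eq:fit} and \eqref{eq:freeze} give
\begin{equation}\label{eq:approximate}
 \|\cM(\bar u)\|_{0,\mu+2}\le C\Lambda,\qquad \langle\bar u\rangle\le\langle u\rangle+CR^\alpha.
\end{equation}
For the second bound, note that the norm of $DW_{u_c}$ on a cell of size $\rho\le2R$ is independent of $\rho$, up to an error $\lesssim R$. At size $2R$ it is within $CR^\alpha$ of the norm of $DW_u$.

\smallskip\noindent\emph{The real hypersurface.}
Fix a real $y_0$ and put $X_0=(\gamma(y_0),y_0)$. Freezing $a$ and $b$ at $y_0$ gives a minimal cylinder with spine through $X_0$. Choose affine coordinates in which $X_0=0$, $g(X_0)=\euc$, and this cylinder is $\bC'\times\R^k$. It differs from $F_{u_c}$ by $\lesssim\rho^2$ in $B_\rho$.

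By (c), \eqref{eq:core} and \eqref{eq:fit}, every point of $\spt V\cap B_{2R}$ satisfies $\dist(x,\bC')\le CR^{1+\alpha}$ or $|x|\le C\sigma$. Apply Lemma~\ref{lem:nonconc} to $R^{-1}V$ with $l=1/c$. The metric error is $O(R)$. Points of the first kind contribute $CR^\alpha$ to the right-hand side. Points of the second kind contribute $C(\sigma/R)^l=C\sigma$. Thus
\begin{equation}\label{eq:distance}
 \dist(x,\bC')\le C\Lambda|x|^{-\mu}\qquad\text{on }\spt V\cap B_R.
\end{equation}

Put $\varrho=\Lambda^{1/(1+\mu)}$, so that $\varrho\ll\sigma_1$. Apply Allard's theorem on successively smaller cells; the constancy theorem and the density bound give multiplicity one. In $B_{R/2}\cap\{|x|\ge C\varrho\}$, the varifold $V$ is then a normal graph over $\bC'\times\R^k$, of size $C\Lambda|x|^{-\mu}$ in scale-invariant $C^4$. Since $y_0$ is arbitrary, $u^V$ extends to $r\ge\sigma_1$. Together with (c) and \eqref{eq:fit}, this gives
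\begin{equation}\label{eq:real}
 \|u^V-\bar u\|_{2,\mu}\le C\Lambda\qquad\text{on }\{\sigma_1\le r\le4\}\times B_s.
\end{equation}
In particular, $V$ is graphical over $B_s$ to every depth up to $(1+c)T$.

\subsection{The equation along complex contours}\label{sec:contours}
We now correct $\bar u$ to an exact solution.

\begin{lemma}\label{lem:solve}
There is a solution of $\cM(\hat u)=0$ on $\{\sigma_1\le r\le4\}\times D_s$, holomorphic in $z$ and real for real $z$, such that
\begin{equation}\label{eq:correction}
 \|\hat u-\bar u\|_{2,\mu}\lesssim\Lambda,\qquad\langle\hat u\rangle\le\langle u\rangle+\sigma^c.
\end{equation}
Over $B_s$, we have $\hat u=u^V$ on $\{r=4\}$ and
\begin{equation}\label{eq:improved}
 \|\hat u-u^V\|_{2,\beta}\le\sigma^{(1+c)(1+\alpha+\beta)}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the contours.}
For a unit vector $\be$, let $h_s(y)=\sup\{\tau\ge0:y+i\tau\be\in D_s\}$ on $B_s$, and let $h_s=0$ elsewhere. Implicit differentiation of $N=s$ gives
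\begin{equation}\label{eq:slopes}
 |\partial_\be h|\le1/\vartheta,\qquad|\nabla^\perp h|\le1/(1+\vartheta)
\end{equation}
for $h=h_s$, where $\nabla^\perp$ is the gradient orthogonal to $\be$. Let $h$ be the mollification of $h_{s-\ell}$ at scale $\ell/2$. It satisfies \eqref{eq:slopes} and $|D^jh|\le C_jT^{j-1}$. The triangle inequality for $N$ gives $h_{s-2\ell}\le h\le h_s$. We call the maps
\[
 Z(y)=y+i\tau h(y)\be,\qquad0\le\tau\le1,
\]
the \emph{contours in $D_s$}. They are real outside $B_s$. As $\be$ varies, they cover $D_{s-2\ell}$. Along a contour we interpret $\partial_z$ as $(DZ^{\mathsf T})^{-1}\partial_y$, and we take norms in the variables $(\xi,y)$.

\smallskip\noindent\emph{Step 2: the Dirichlet problem.}
Choose cutoffs $\chi_1,\chi_2$ at scale $\ell$, supported in $B_s$, with $\chi_1=1$ on $B_{s-2\ell}$ and $\chi_2=1$ on $\spt\chi_1$. Write
\[
 \cM(\bar u+v)=\cM(\bar u)+\cL v+\mathcal Q(v),\qquad\mathcal N(v)=\cL v+\chi_2\mathcal Q(v),
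\]
and extend $\cL$ to a torus in $y$ as in Appendix~\ref{app:weighted}. For real $y$ put
\[
 v^V=\chi_1(u^V-\bar u),\qquad f=\mathcal N(v^V).
\]
Over $B_{s-2\ell}$ we have $f=-\cM(\bar u)$, which is holomorphic. Thus $f$ is defined along every contour $Z$ in $D_{s-3\ell}$. By \eqref{eq:approximate} and \eqref{eq:real}, it satisfies $\|f\|_{0,\mu+2}\lesssim\Lambda$ there.

If $\|v_1\|_{2,\mu}+\|v_2\|_{2,\mu}\lesssim\Lambda$, the first bound in \eqref{eq:exponents} gives
\begin{equation}\label{eq:quadratic}
 \|\chi_2(\mathcal Q(v_1)-\mathcal Q(v_2))\|_{0,w+2}\lesssim\sigma^{9\alpha/10}\|v_1-v_2\|_{2,w}\qquad(w=\mu,\beta).
\end{equation}
Lemma~\ref{lem:linear} and the contraction principle therefore give a solution $v[Z]$ of
\[
 \mathcal N(v)=f,\qquad v=0\ \text{ on }\{r=\sigma_1\}\cup\{r=4\},
\]
with $\|v[Z]\|_{2,\mu}\lesssim\Lambda$. It is unique among solutions of this size, and its linearization is invertible.

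On the real contour, $v[\mathrm{id}]$ is real and $v^V$ solves the same equation. Their boundary values differ only at $r=\sigma_1$. Subtract a cutoff of $v^V$ near this radius, and apply Lemma~\ref{lem:linear} and \eqref{eq:quadratic} with $w=\beta$. This gives
\[
 \|v^V-v[\mathrm{id}]\|_{2,\beta}\lesssim\Lambda\sigma_1^{\beta-\mu}.
\]
By \eqref{eq:exponents}, this proves \eqref{eq:improved} for $\hat u=\bar u+v[\mathrm{id}]$.

\smallskip\noindent\emph{Step 3: holomorphic extension.}
Let $Z-\mathrm{id}$ vary among $\CC^k$-valued $C^3$ maps supported in $\overline{B_{s-3\ell}}$. The problem depends holomorphically on $Z$. By the implicit function theorem, $v[Z]$ is defined and holomorphic in $Z$ near the contours.

Where $Z$ varies, the equation is $\cM(\bar u+v)=0$. Uniqueness therefore gives $v[Z\circ\varphi]=v[Z]\circ\varphi$ for real diffeomorphisms $\varphi$ that are supported there and close to the identity. For smooth $Z$, differentiation gives
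\begin{equation}\label{eq:variation}
 \dot v=\dot Z\cdot\partial_zv
\end{equation}
whenever $\dot Z$ is the image under $DZ$ of a smooth real vector field. Both sides are complex linear in $\dot Z$, so \eqref{eq:variation} holds for all smooth variations.

It follows that $v[Z](\cdot,y)$ is unchanged along deformations that fix $Z(y)$. Next let $\chi=1$ near $y_0$, and apply \eqref{eq:variation} to the family $Z+\chi\zeta$, $\zeta\in\CC^k$. Near $y_0$, it shows that $v[Z+\chi\zeta](\cdot,y)$ is a holomorphic function of $Z(y)+\zeta$ alone. Hence, for $(Z',y)$ near $(Z,y_0)$, the function $v[Z'](\cdot,y)$ is the value at $Z'(y)$ of a single holomorphic germ.

As $\tau$ runs from $0$ to $1$, these germs continue $v[\mathrm{id}]$ along the segment from $y_0$ to $y_0+ih(y_0)\be$. Every $z\in D_{s-5\ell}$ is reached from $\re z$ along such a segment. Thus $v[\mathrm{id}]$ extends holomorphically to $D_{s-5\ell}$, with the bound of Step~2 for each $z$. The equation $\cM(\hat u)=0$ persists by continuation. Cauchy estimates, \eqref{eq:exponents} and \eqref{eq:approximate} give \eqref{eq:correction}.
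\end{proof}

\subsection{Proof of Proposition~\ref{prop:defect}}
Fix $z$, and let $P,\cK,\pi,S$ correspond to $(a(z),b(z))$. For $\sigma_1\le\rho\le\sigma^{1/4}$, the function $v=\hat u-u_c$ and its $z$-derivatives satisfy
\begin{equation}\label{eq:size}
 |v|_{2,\rho}\lesssim\rho^{1+\alpha}+\Lambda\rho^{-\mu}.
\end{equation}
Since $\cM(\hat u)=0$ and $\cM_b(u_c)=0$, the estimates \eqref{eq:freeze} and \eqref{eq:exponents} give
\[
 |Pv|_{0,\rho}\le T^C+C\rho^{-3}|v|_{2,\rho}^2\le\rho^{w_0-2}.
\]
Let $\chi(r)$ cut off to this range of radii. Write $P(\chi v)=f_1+f_2$, where $f_2$ is the commutator near $r=\sigma_1$. Then
\[
 |f_1|_{0,\rho}\lesssim\sigma^{-\alpha/12}\rho^{w_0-2},\qquad
 |f_2|_{0,\rho}\lesssim\Lambda\sigma_1^{\beta-\mu}\rho^{-\beta-2}.
\]
The factor $\sigma^{-\alpha/12}$ comes from the commutator near $r=\sigma^{1/4}$. The function $Q=G_-f_1-G_+f_1$ belongs to $\cK$ and is holomorphic in $z$. Moreover $\chi v=Q+G_+f_1+G_-f_2$. The last two terms are
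\[
 \lesssim\rho^{1+\alpha}(\rho/\sigma^{1/4})^{\alpha/3}+\Lambda\sigma_1^{\beta-\mu}\rho^{-\beta}.
\]
By \eqref{eq:exponents}, for each $z$ we obtain
\begin{equation}\label{eq:expansion}
 |\hat u-u_c-Q|_{2,\rho}\le\sigma^c\rho^{1+\alpha}\qquad(\sigma^{1+c}\le\rho\le\sigma^{1/2}).
\end{equation}

Define $q(t,z)=e^{tS}\pi(Q)$. Since $1-d_1<1+\mu$, Lemma~\ref{lem:modes}(1) and Gronwall's inequality give \eqref{eq:growth}.

To prove (2), we check Definition~\ref{def:attainable} for $\hat u$ at depth $T'$. Graphicality was shown in Section~\ref{sec:extension}, and (c) follows from \eqref{eq:improved}. Since $1/T-1/T'\ge1/(2T^2)$, condition (a) follows from \eqref{eq:correction}. The same margin gives (b) for $t\le T/2$, where $\bar u_t=u_t$ and $\|\hat u_t-u_t\|_\fB\le\sigma^{1/4}e^{-\alpha t}$. For $T/2\le t\le T'$, we use \eqref{eq:expansion}, Lemma~\ref{lem:modes}(2) and \eqref{eq:growth}:
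\[
 \|\hat u_t\|_{\fB/\fA}\le C|q(t,z)|+\sigma^ce^{-\alpha t}\le(C/T+\sigma^c)e^{-\alpha t}.
\]
This proves (b) and the proposition.\qed

\subsection{Proof of Lemma~\ref{lem:ends}}\label{sec:ends}
(1) By Allard's theorem, $V_i$ is graphical to any fixed depth over $B_1$ for large $i$, and $u^{V_i}\to0$ smoothly. By interior analytic estimates \cite{Mor}, the normal graph functions of $V_i$ extend to a fixed complex neighborhood of $\{1\le r\le4\}\times\overline{B_1}$ and tend to zero there. The implicit function theorem defining $u^{V_i}$ preserves holomorphic dependence on $y$. Thus $u^{V_i}$ extends to $\{1\le r\le4\}\times\BB_{2s_0}$ for a fixed $s_0\le1/2$, and tends to zero there.

Let $\bar u$ be $u^{V_i}$ times a radial cutoff that vanishes for $r\le1$ and equals one for $r\ge2$. For fixed $T=T_0$, the source $f$ in the proof of Lemma~\ref{lem:solve} tends to zero as $i\to\infty$. That proof then gives solutions $\hat u\to0$ over $D_{s_0}$. They satisfy Definition~\ref{def:attainable} for large $i$.

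(2) Now $u^V$ is defined for all $0<r\le4$. Since $|DW_{u^V}|\le2\delta$, the limit $\gamma_\infty(y)=\lim_{r\to0}\Pi u^V(r,y)$ exists and is $C\delta$-Lipschitz. By \eqref{eq:core}, $\spt V$ consists of the regular image of $F_{u^V}$ and the graph of $\gamma_\infty$.

Let $u_j$ be the solution at depth $T_j$. The functions $\Pi u_j(e^{-T_j},\cdot)$ are holomorphic and uniformly bounded on $D_s$. By (c), they converge to $\gamma_\infty$ on $B_s$. Montel's theorem shows that $\gamma_\infty$ is analytic. Finally, apply \eqref{eq:distance} at the depths $T_j$. Since $|\gamma-\gamma_\infty|\le C\sigma\ll R$, each point of the graph has a multiplicity-one tangent cone $\bC'\times\R^k$ as in Lemma~\ref{lem:family}. It is therefore singular, with density $\Theta(\bC)$.\qed

\section{Proposition~\ref{prop:bounds}: Upper bounds for the defect}\label{sec:bounds}
We keep the notation of Section~\ref{sec:defect}. The first bound compares two holomorphic solutions that both approximate $V$ over the real ball. It uses the gap between the weights $\mu$ and $\beta$. The second follows from the monotonicity formula.

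\subsection{Comparison with a deeper solution}
Let $\tilde u$ be a solution attaining $(T',s')$. Put $\sigma'=e^{-T'}$ and $v=\hat u-\tilde u$, on their common domain. Averaging the linearization along the segment between them gives $\cL v=0$, with $\cL$ of the form \eqref{eq:linearized}. For real $z$, condition (c) and \eqref{eq:improved} give
\begin{equation}\label{eq:real-difference}
 \|v\|_{2,\beta}\le2(\sigma')^{1+\alpha+\beta}.
\end{equation}
Also $v=0$ on $\{r=4\}$, for real $z$ and hence for all $z$.

Choose a cutoff $\chi(y)$ at scale $\ell$, supported at distance at least $\ell$ from the boundary of the common real ball. Let $Z$ be a contour that is real wherever $\chi\ne1$, and put
\[
 E=\sup_y\|v_{T'}(\cdot,Z(y))\|_\fB<\infty.
\]
Let $\zeta(r)$ vanish for $r\le2\sigma'$ and equal one for $r\ge3\sigma'$. Apply Lemma~\ref{lem:linear} with weight $\beta$ to $\chi\zeta v$. The commutator with $\chi$ is controlled by \eqref{eq:real-difference}. By interior Schauder estimates, the commutator with $\zeta$ has norm at most $CE(\sigma')^{1+\beta}$. Thus, where $\chi=1$,
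\begin{equation}\label{eq:outward}
 \|v_{T'-\tau}\|_\fB\lesssim e^{-(1+\beta)\tau}(E+e^{-\alpha T'})\qquad(2\le\tau\le T/2).
\end{equation}

Now use \eqref{eq:expansion} for $\hat u$ and \eqref{eq:fit} for $\tilde u$. For each $z$ there is $Y\in\cK+\fA$ with $\|v_t-Y_t\|_\fB\le Ce^{-\alpha t}$ for $T/2\le t\le T'$. Lemma~\ref{lem:modes}(3) gives
\[
 \|v_{T'}\|_\fB\le Ce^{(1+\mu)\tau}\bigl(\|v_{T'-\tau}\|_\fB+e^{-\alpha(T'-\tau)}\bigr).
\]
Combine this with \eqref{eq:outward} where $\chi=1$, and use \eqref{eq:real-difference} elsewhere. We obtain
\[
 E\le T^Ce^{-\kappa\tau/2}E+T^Ce^{(1+\mu+\alpha)\tau}e^{-\alpha T'}.
\]
Taking $\tau$ to be a large multiple of $\log T$ yields $E\lesssim e^{-\alpha T'}$. By (b) for $\tilde u$, \eqref{eq:expansion} and Lemma~\ref{lem:modes}(2), we have $|q(T',\cdot)|\lesssim e^{-\alpha T'}$ along $Z$. These contours cover $D_{s'-1/T}$, which proves Proposition~\ref{prop:bounds}(1).

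\subsection{Points of high density}\label{sec:density}
Let $p=(x_0,y_0)$ have density at least $\Theta(\bC)$. It is not in the graphical region found after \eqref{eq:distance}. Hence $e_0:=|x_0-\gamma(y_0)|\le C\varrho$. Put
\[
 \eps=e_0/R+R^\alpha.
\]

\smallskip\noindent\emph{Step 1: the density excess.}
Use the affine coordinates of Section~\ref{sec:extension}, translated so that $p=0$. In $B_{R/3}\cap\{|x|\ge C\varrho\}$, the varifold $V$ is a normal graph over the translate of $\bC'\times\R^k$ with vertex $p$. Its height $\mathsf w$ satisfies
\[
 |\mathsf w|/r+|\nabla\mathsf w|\le C(e_0/r+\Lambda r^{-1-\mu}).
\]
The cylinder is a minimal cone. Hence both the area element and $|X|^2$ differ from their values on the cylinder only at second order in $\mathsf w$. The omitted tube has mass at most $C\varrho^nR^k$, by the density bound. The metric contributes a relative error $O(R)$.

Integrate a smooth nonincreasing radial cutoff that equals one on $B_{R/8}$ and vanishes outside $B_{R/4}$. Since $n>2+2\mu$, an average of the density ratios at these radii is at most
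\[
 \Theta(\bC)+C\bigl(e_0^2R^{-2}+\Lambda^2R^{-2-2\mu}+(\varrho/R)^n+R\bigr)\le\Theta(\bC)+C\eps^2.
\]
The monotonicity formula, whose error is $O(R)$, and the bound $\Theta_V(p)\ge\Theta(\bC)$ now give
\begin{equation}\label{eq:monotonicity}
 \int_{B_{R/8}}|X^\perp|^2|X|^{-n-k-2}\,d\|V\|\le C\eps^2.
\end{equation}

\smallskip\noindent\emph{Step 2: the bound for $q$.}
Return to the original coordinates. Consider the cell of size $\rho$ at $y_0$, where $\sigma^{1+c}\le\rho\le R/100$. With $F=F_{u^V}$, the covector $\mathbf n$ annihilates $r\partial_rF$ and $\partial_yF$. Thus
\[
 \mathbf n(F-p)=\mathbf n(W_\varphi),\qquad
 \varphi=u^V-r\partial_ru^V-(y-y_0)\cdot\partial_yu^V-x_0\cdot\nu.
\]
Since $\mathbf n$ is $O(\delta)$-close to $\nu$, we have $\|\varphi\|_{L^2(\Sigma)}\le2\|\mathbf n(W_\varphi)\|_{L^2(\Sigma)}$ for each $(r,y)$. By \eqref{eq:monotonicity}, the $L^2$ average of $\varphi$ on the cell is at most $C\eps\rho$.

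Replacing $u^V$ by $\hat u$ changes $\varphi$ by at most $C\rho^{1+\alpha}$, by \eqref{eq:improved}. Setting $y=y_0$ afterwards changes it by $\lesssim\rho^2$, by Cauchy estimates. Using \eqref{eq:expansion}, we conclude that the $L^2$ average over $\{\rho\le r\le4\rho\}$ of
\begin{equation}\label{eq:radial}
 (\gamma(y_0)-x_0)\cdot\nu+Q-r\partial_rQ
\end{equation}
is at most $C\eps\rho$.

First take $\rho=\theta R$, with $\theta$ a small constant. By \eqref{eq:size} and \eqref{eq:expansion}, $|Q|_{2,\rho}\lesssim R^{1+\alpha}$. Thus $e_0\le C\theta\eps R+T^CR^{1+\alpha}$. Absorbing the first term gives $\eps\lesssim R^\alpha$.

Next take $\rho=\sigma^{1+c}$ in \eqref{eq:radial}. Lemma~\ref{lem:modes}(2) gives
\[
 |q((1+c)T,y_0)|\lesssim R^\alpha=e^{-\alpha(1-c)T}.
\]
For $t=(1+c/2)T$, the first inequality in \eqref{eq:growth} then yields $e^{\alpha t}|q(t,y_0)|\lesssim e^{-2\alpha cT}$. This proves Proposition~\ref{prop:bounds}(2).\qed

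\section{The singular set}\label{sec:singular}
We now apply Theorem~\ref{thm:holes} to blow-ups. Near a point $p$ we use analytic coordinates with $g(p)=\euc$. If $p_i\to p$ and $\rho_i\to0$, the metrics rescaled at $(p_i,\rho_i)$ satisfy the hypothesis of that theorem. Write $\cZ=\{\Theta_V\ge\Theta_V(p)\}$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Almgren's stratification, the points with no tangent cone invariant under $k$ independent translations form a set of dimension at most $k-1$. At every other point of $\mathcal S_k$ the density is that of an admissible cone. There are only countably many such densities. Indeed, smooth links form a separable space, and the density of minimal cones is constant near an integrable one.

If the theorem fails, some set $A=\{\Theta_V=\theta\}\cap\mathcal S_k\setminus\cR_k$ has $\cH^d(A)>0$ with $d>k-1$. By the density theorem for Hausdorff content \cite[\S3]{Sim83}, there are $p\in A$ and $\rho_i\to0$ with
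\[
 \liminf_{i\to\infty}\rho_i^{-d}\cH^d_\infty(\cZ\cap B_{\rho_i}(p))>0.
\]
Pass to a tangent cone along these scales. By upper semicontinuity of density, the rescaled sets $\cZ$ accumulate only on its spine. The spine thus has positive $d$-dimensional content, and so has dimension at least $k$. Since $p\in\mathcal S_k$, the cone is an admissible cylinder. Theorem~\ref{thm:holes} gives $p\in\cR_k$, a contradiction.

For the last assertion, take $k=m-7$. Then $\mathcal S_k=\Sing V$, and $\cR_k$ is relatively open in it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simon}]
Here $\cR_k$ corresponds to the interior of $E$. If $\dim_\cH E>k-1$, this interior is nonempty by Theorem~\ref{thm:structure}. If it is not all of $\R^k$, some ball contained in it touches its boundary at a point $y\in E$. Theorem~\ref{thm:holes}, applied to blow-ups at $(0,y)$, shows that $y$ is an interior point. This is a contradiction.
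\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $\bC$ be $C_{3,3}$ or $C_{2,4}$. By Huang--Zhao \cite[Theorem~1.2]{HZ}, a stationary integral cone sufficiently close to $\bC\times\R^k$ as a varifold is a rotation of it.

\medskip\noindent\textbf{Step 1. All nearby blow-ups are cylinders.}
Let $p_i\in\cZ$ converge to $p$, and let $\rho_i\to0$. By monotonicity, every limit of the rescalings at $(p_i,\rho_i)$ is a cone. We claim that it is a rotation of $\bC\times\R^k$.

From a sequence of scales realizing the given tangent cone, choose $\rho_i'\to0$ with $\rho_i+|p_i-p|=o(\rho_i')$. The varifold distance from the rescaling at $(p_i,\rho)$ to the set of rotations of $\bC\times\R^k$ is continuous in $\rho$. It tends to zero at $\rho=\rho_i'$. If it did not tend to zero at $\rho=\rho_i$, intermediate scales would produce a cone at any prescribed small positive distance from that set. This contradicts the cited theorem.

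Every tangent cone at a point $p_i$ is approximated by rescalings at that point. The claim and the cited theorem thus show that all tangent cones at points of $\cZ$ near $p$ are rotations of $\bC\times\R^k$. By Theorem~\ref{thm:structure}, $\cZ\setminus\cR_k$ has dimension at most $k-1$ near $p$.

\medskip\noindent\textbf{Step 2. Analytic points propagate.}
It remains to show that $p\in\cR_k$ if points $p_i\in\cZ\cap\cR_k$ converge to $p$. Fix $a_0>0$ such that every $1$-Lipschitz $k$-dimensional graph through the center of $B_1$ has $k$-dimensional content at least $a_0$ in $B_1$. Let $\rho_i>0$ be the supremum of the radii, below a fixed small one, such that
\[
 \cH^k_\infty(\cZ\cap B_\rho(p_i))\ge a_0\rho^k\qquad\text{for all }\rho<\rho_i.
\]
Suppose that $\rho_i\to0$ along a subsequence. By Step~1, Theorem~\ref{thm:holes} applies to a subsequence of the rescalings at $(p_i,\rho_i/2)$. It extends the displayed bound up to $2\rho_i$, a contradiction.

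Hence the $\rho_i$ are bounded below. It follows that $\cH^k_\infty(\cZ\cap B_{2\rho}(p))\ge a_0\rho^k$ for all small $\rho$. Theorem~\ref{thm:holes} gives $p\in\cR_k$.

\medskip\noindent\textbf{Step 3. The Simons cone.}
Let $V$ be an area-minimizing boundary and $\bC=C_{3,3}$. Outside a set of dimension at most $k-1$, every singular point has a tangent cone $\bC'\times\R^k$, where $\bC'\subset\R^8$ is nonflat with smooth connected link. By \cite{OAI}, a closed connected minimal hypersurface of the sphere that is not totally geodesic has at least the volume of the smallest minimal Clifford product. In $S^7$ this product is the link of $C_{3,3}$. All these points therefore belong to $\cZ$, and the last assertion follows.
\end{proof}

\appendix
\section{Weighted estimates}\label{app:weighted}
Both estimates in this appendix are proved by blow-up. They reduce to the following Liouville lemma, which is the usual analysis of the model problem for an edge operator \cite{Maz}.

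\begin{lemma}\label{lem:liouville}
Let $\mathsf a$ be a complex quadratic form on $\R^k$ with $\mathsf a(\omega)\notin(-\infty,0]$ for $\omega\ne0$. Let $\mu\le w\le\beta$ and $r_0\ge0$. Suppose that $(L_\bC+\mathsf a(\partial_y))v=0$ and $|v|\le Cr^{-w}$ on $\{r>r_0\}\times\R^k$. If $r_0>0$, suppose also that $v=0$ on $\{r=r_0\}$. Then $v=0$.
\end{lemma}

\begin{proof}
Put $\kappa_j=\beta+d_j\ge\kappa$. The function $f=r^\beta\int_\Sigma v\phi_j$ satisfies
\[
 f_{rr}+r^{-1}f_r-\kappa_j^2r^{-2}f+\mathsf a(\partial_y)f=0,\qquad|f|+r|f_r|\le Cr^{\beta-w}.
\]
Take the Fourier transform in $y$. On $\{\omega\ne0\}$ it has the form $A_1I_{\kappa_j}(r\sqrt{\mathsf a})+A_2K_{\kappa_j}(r\sqrt{\mathsf a})$, where $\re\sqrt{\mathsf a}>0$ and $A_1,A_2$ are distributions in $\omega$. Up to sign, $A_1$ and $A_2$ equal $r$ times the Wronskians of $\hat f$ with the $K$- and $I$-solutions, respectively.

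Test against a function compactly supported in $\{\omega\ne0\}$. As $r\to\infty$, the exponential decay of $K_{\kappa_j}$ gives $A_1=0$. If $r_0=0$, letting $r\to0$ gives $A_2=0$. If $r_0>0$, the boundary condition gives $A_2=0$, because $K_{\kappa_j}$ has no zeros in the right half-plane.

Thus $f$ is a bounded polynomial in $y$, so it does not depend on $y$. It is then a combination of $r^{\pm\kappa_j}$. Since $0\le\beta-w<\kappa_j$, the growth and boundary conditions force $f=0$.
\end{proof}

\subsection{The linearized operator along a contour}
Regard $y$ as a point of the torus $\R^k/8\mathbb Z^k$. Let $Z=y+ih(y)\be$, where $h$ is supported in $B_1$ and satisfies \eqref{eq:slopes} and $|D^jh|\le C_jT^{j-1}$. Let $\cL$ be an operator of the form \eqref{eq:linearized} along $Z$. If the coefficients $a_j$ are given only over a ball, we extend them by composing with the nearest-point projection onto it and multiplying by a fixed cutoff equal to one on $B_1$. This preserves the bounds in \eqref{eq:linearized}.

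\begin{lemma}\label{lem:linear}
Let $\delta$ be small depending on $\vartheta$. Let $T\le t\le2T$ and $w\in\{\mu,\beta\}$. On $\{e^{-t}\le r\le4\}$, the problem $\cL v=f$ with zero boundary values has a unique solution, and
\[
 \|v\|_{2,w}\lesssim\|f\|_{0,w+2}.
\]
\end{lemma}

\begin{proof}
By the method of continuity, starting from $h=0$ and $a_j=0$, it suffices to prove the estimate. Let $L_Z$ be the operator with $a_j=0$.

\smallskip\noindent\emph{1. Coercivity.}
Take $\be=e_1$, write $\nabla h=(h_1,h')$, and put $\mathsf J=\det DZ=1+ih_1$. Then $\partial_{z_1}=\mathsf J^{-1}\partial_{y_1}$ and $\partial_{z'}=\partial_{y'}-ih'\partial_{z_1}$. The principal coefficients of $\sum\partial_{z_i}^2$ form a quadratic form $\mathsf a$ with
\begin{equation}\label{eq:symbol}
 \re\bigl(\mathsf J\,\mathsf a(\omega)\bigr)=\frac{1-|h'|^2}{|\mathsf J|^2}\,\omega_1^2+|\omega'|^2.
\end{equation}
By \eqref{eq:slopes}, this is uniformly positive. Since $\re\mathsf J=1$, the operator $\mathsf JL_Z$ is strongly elliptic, and $\mathsf a(\omega)\notin(-\infty,0]$ for $\omega\ne0$.

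The derivatives $\partial_z$ can be integrated by parts against $\mathsf J\,dy$, and $\mathsf J$ does not depend on $\xi$. Strict stability gives $\int(|\nabla_\xi v|^2-|A|^2|v|^2)\ge\kappa^2\int|v|^2r^{-2}$. Together with \eqref{eq:symbol}, this yields
\[
 -\re\int(L_Zv)\,\bar v\,\mathsf J\ge C^{-1}\int\bigl(|\nabla v|^2+r^{-2}|v|^2\bigr).
\]
The map $\Pi$ is bounded on $L^2(\Sigma)$ and commutes with $\partial_r$ and $\partial_y$. After one integration by parts in the second-order term, $\cL-L_Z$ contributes at most $C\delta$ times the last integral. Since $w\le\beta$ and $n-2=2\beta$, we obtain
\begin{equation}\label{eq:energy}
 \|v/r\|_{L^2}\le C\|rf\|_{L^2}\le CT^{1/2}\|f\|_{0,w+2}.
\end{equation}

\smallskip\noindent\emph{2. The region near the spine.}
We claim that there is a constant $K_0$ such that
\begin{equation}\label{eq:inner}
 \|v\|_{2,w}\le C\|\cL v\|_{0,w+2}
\end{equation}
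whenever $v$ vanishes for $r\ge r_1:=1/(K_0T)$ and on the inner boundary. On such functions $\cL-L_Z$ has norm $O(\delta)$, so it suffices to treat $L_Z$.

If the claim fails, there is a sequence with $K_0\to\infty$, $\|v\|_{2,w}=1$ and $\|L_Zv\|_{0,w+2}\to0$. Schauder estimates on cells give points at which $r^w|v|\ge1/C$. Rescale these points to $r=1$, $y=0$. The rescaled contours converge to an affine map. The normalized functions converge to a nonzero solution as in Lemma~\ref{lem:liouville}, a contradiction.

\smallskip\noindent\emph{3. Conclusion.}
On $\{r\ge r_1/8\}$, apply local Schauder estimates at scale $r_1$, on which the coefficients are uniformly controlled. We take these estimates on products of $\Sigma$ with cubes in $(r,y)$, so that the small terms containing $\Pi v$ are absorbed. The norm of $v$ on $\{r\ge r_1/4\}$ is then $\lesssim\|f\|_{0,w+2}+\|v/r\|_{L^2}$. Combine this with \eqref{eq:energy}, and apply \eqref{eq:inner} to a radial cutoff of $v$.
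\end{proof}

\subsection{Nonconcentration}
Strict minimality is used only in the next lemma.

\begin{lemma}\label{lem:nonconc}
For each $l\ge1$ there are $\eps,r_0,C_l>0$ with the following property. Let $\bC'$ be a minimal cone whose link is $\eps$-close to $\Sigma$ in $C^2$. Let $V$ be a stationary integral varifold in $B_2$ for a metric with $\|g-\euc\|_{C^4}\le\eps$, with all density ratios at most $\frac74\Theta(\bC)$. Put
\[
 \Psi(X)=\dist(x,\bC')\,|x|^\mu(2-|X|)^l.
\]
Then
\[
 \sup_{\spt V}\Psi\le C_l\Bigl(\|g-\euc\|_{C^4}+\sup_{\spt V\cap\{|x|\ge r_0(2-|X|)\}}\Psi\Bigr).
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\eps,r_0\to0$ and $C_l\to\infty$, and let $X_i=(x_i,y_i)$ maximize $\Psi$. Then $|x_i|=o(2-|X_i|)$. Put $\epsilon_i=\dist(x_i,\bC_i')/|x_i|\in(0,1]$. Since $\Psi(X_i)\le2^{1+\mu+l}\epsilon_i$, we also have $\|g_i-\euc\|_{C^4}=o(\epsilon_i)$.

Translate $y_i$ to zero and dilate by $1/|x_i|$. On each fixed ball, the rescaled supports eventually satisfy $\dist(x,\bC'_i)\le2\epsilon_i|x|^{-\mu}$. A subsequence converges to a nonzero stationary integral varifold $V_\infty$ in all of $\R^{n+1+k}$.

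Suppose first that $\epsilon_i\to0$. The constancy theorem and the density bound give $V_\infty=\bC\times\R^k$, with multiplicity one. By Allard's theorem, the convergence is smooth away from the spine. The heights over $\bC_i'\times\R^k$, divided by $\epsilon_i$, converge to a nonzero Jacobi field bounded by $2r^{-\mu}$. This contradicts Lemma~\ref{lem:liouville}.

Otherwise we may assume that $\spt V_\infty$ is not contained in $\bC\times\R^k$. By \cite{HaS}, the complement of $\bC$ is foliated by smooth connected minimal hypersurfaces $H_\lambda$, $\lambda\ne0$, which are dilations of $H_{\pm1}$. Strict stability and strict minimality allow us to normalize them so that $H_\lambda$ is asymptotic to the graph of $\lambda r^{d_1}\phi_1$. Let $\lambda(x)$ be the parameter of the leaf through $x$, with $\lambda=0$ on $\bC$. By homogeneity, $|\lambda(x)|\le C\dist(x,\bC)|x|^{-d_1}$.

Since $\mu>-d_1$, the function $\lambda$ is bounded on $\spt V_\infty$ and tends to zero uniformly as $|x|\to\infty$. It does not vanish identically; say its supremum is $\lambda_*>0$. After translating in $y$ and passing to another limit, the supremum is attained. By the strong maximum principle \cite{SW}, the support then contains $H_{\lambda_*}\times\R^k$. This contradicts the decay of $\lambda$.
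\end{proof}

\section{Plurisubharmonic functions on thin real sets}\label{app:psh}
The following estimate is of a standard type, and we include a proof. The mass bound \eqref{eq:mass} is a known property of closed positive currents near a totally real subspace; compare \cite{BS}.

\begin{lemma}\label{lem:psh}
Let $\varphi\le0$ be plurisubharmonic on $\BB_1\subset\CC^k$, with $\sup_{\BB_{1/2}}\varphi\ge-1$. Let $\mathfrak m$ be a measure on $B_{1/8}\subset\R^k$ with $\mathfrak m(B_\rho(y))\le\rho^d$ for all balls, where $d>k-1$. Then $\int|\varphi|\,d\mathfrak m\le C(k,d)$.
\end{lemma}

\begin{proof}
These functions form a bounded family in $L^1_{\rm loc}(\BB_1)$. We first claim that
\[
 \int_{B_{1/2}}|\varphi(y+iy')|\,dy\le C\qquad(|y'|\le1/4).
\]
Cover the slice by small cubes. Over each cube, take the product of the half-discs whose diameters are its doubled edges. The $L^1$ bound gives a point with $\varphi\ge-C$ at a definite distance from the boundary of this product. Apply the Poisson inequality in each variable, and keep only the contribution of the cube. The discarded terms are nonpositive, so the claim follows.

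Let $\chi\ge0$ be supported in $B_{1/2}$ and equal to one on $B_{1/4}$. Put $m(y')=\int\varphi(y+iy')\chi(y)\,dy$. For each unit vector $\be$, plurisubharmonicity gives $((\be\cdot\partial_y)^2+(\be\cdot\partial_{y'})^2)\varphi\ge0$. By the claim, $m$ is bounded and $D^2m\ge-C$. Hence $m$ is uniformly Lipschitz on $\{|y'|\le1/5\}$. Testing the measure $\Delta\varphi$ with $\chi(y)$ times a cutoff in $y'$ at scale $\rho$ gives
\begin{equation}\label{eq:mass}
 \Delta\varphi\bigl(\{|y|<1/4,\ |y'|<\rho\}\bigr)\le C\rho^{k-1}\qquad(\rho\le1/10).
\end{equation}

For $y\in B_{1/8}$, Jensen's formula in $\R^{2k}$ and the $L^1$ bound give
\[
 |\varphi(y)|\le C+C\int_0^{1/10}\Delta\varphi(\BB_\rho(y))\,\rho^{1-2k}\,d\rho.
\]
By Fubini's theorem and \eqref{eq:mass}, $\int\Delta\varphi(\BB_\rho(y))\,d\mathfrak m(y)\le C\rho^{d+k-1}$. The lemma follows because $\rho^{d-k}$ is integrable at zero.
\end{proof}

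\end{document}
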